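\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\M}{\mathcal M}
\newcommand{\K}{\mathcal K}
\newcommand{\N}{\mathcal N}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Rr}{\mathcal R}
\newcommand{\Lo}{\mathcal L}
\newcommand{\Ss}{\mathcal S}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fq}{\mathfrak q}
\newcommand{\pa}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}

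\title{Sharp A Priori Estimates for a Relativistic Liquid Body}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove energy estimates in $H^r$, for every integer $r\ge3$, for a relativistic liquid with free boundary in a prescribed spacetime. There is no smallness assumption. The time interval depends only on the $H^s$ norms of the velocity and the boundary, for any $s>5/2$, on the $H^3$ norm of the enthalpy, and on lower bounds for the enthalpy and the Taylor coefficient. The exponent $3$ is optimal: for $5/2<s<3$ the problem is ill-posed in $H^s$, because a focusing sound wave can drive surface waves by parametric resonance.
\end{abstract}
\maketitle

\section{The Relativistic Euler Equations}

Let $g$ be a smooth Lorentzian metric on $\R\times\R^3$ for which the level sets of $t=x^0$ are spacelike. An isentropic barotropic fluid with four-velocity $u$ and specific enthalpy $\sqrt\sigma$ is described by the future-directed timelike field $V=\sqrt\sigma\,u$, which we identify with a one-form. Thus $\sigma=-g(V,V)$. If the fluid fills a bounded domain $\D_t$ at time $t$, the equations of motion are:
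\begin{equation}\label{euler}
\nabla_VV+\tfrac12\nabla\sigma=0,\qquad \nabla_Ve(\sigma)+\nabla_\mu V^\mu=0\qquad\text{in }\D=\bigcup_{0\le t\le T}\{t\}\times\D_t .
\end{equation}
The function $e\in C^\infty(0,\infty)$ encodes the equation of state, and the sound speed $\eta$ is given by $\eta^{-2}=1+2\sigma e'(\sigma)$. We assume only that $e'\ge0$, which means $0<\eta\le1$. A liquid has positive density where its pressure vanishes, and the boundary conditions are, for a constant $\sigma_0>0$:
\begin{equation}\label{bc}
\sigma=\sigma_0\ \text{ on }\Lambda,\qquad V\text{ is tangent to }\Lambda=\bigcup_{0\le t\le T}\{t\}\times\Gamma_t,\qquad \Gamma_t=\pa\D_t .
\end{equation}
Let $n$ be the outward Euclidean unit normal to $\Gamma_t$. The Taylor sign condition is:
\begin{equation}\label{taylor}
a:=-n^i\pa_i\sigma>0\quad\text{on }\Lambda .
\end{equation}
Throughout, $T\le1$, and solutions are smooth: $\Lambda$ is smooth and $V$ is smooth up to the boundary. Smooth data are called \emph{compatible} if $\nabla_V^k(\sigma-\sigma_0)=0$ on $\Gamma_0$ for all $k\geq 0$, with time derivatives computed from \eqref{euler}.

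\subsection{Previous results}
For a Newtonian incompressible liquid, Christodoulou--Lindblad \cite{CL} introduced energies which control the velocity together with the second fundamental form of the boundary; see also Shatah--Zeng \cite{SZ}. That problem is now known to be well-posed with velocity and boundary in $H^s$, $s>5/2$, by Wang--Zhang--Zhao--Zheng \cite{WZZZ} and Ifrim--Pineau--Tataru--Taylor \cite{IPTT}.

For a Newtonian compressible liquid, existence is due to Lindblad \cite{L}, and estimates in the style of \cite{CL} to Lindblad--Luo \cite{LL}. The closest work to ours is that of Luo--Zhang \cite{LZ}. They prove Hadamard well-posedness with velocity and boundary in $H^s$ and enthalpy in $H^{s+1/2}$, for $s>3$. They leave open the optimal exponents, and whether $s>5/2$ can be reached.

In the relativistic setting, Ginsberg \cite{G} proved estimates of order $r\ge5$ for \eqref{euler}--\eqref{taylor} when the fluid velocity is small. No smallness is needed in the estimates and existence theorem of Oliynyk \cite{O1,O2}. Existence was also proved by Trakhinin \cite{Tr}, by Miao--Shahshahani--Wu \cite{MSW} for $\eta=1$, and by Ginsberg--Lindblad \cite{GL} for $r\ge10$ and $\eta$ near $1$. See \cite{MS,HHM} for the coupling to Einstein's equations. As far as we know, all of these results on compressible liquids need more derivatives than Theorem \ref{main} below, and no optimal exponent was known.

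\subsection{Energy estimates}
Let $\K_s(t)$ be the infimum of all $M\ge2$ with the following properties:
\begin{itemize}
\item $\|V\|_{H^s(\D_t)}\le M$ and $\D_t\subset\{|x|\le M\}$;
\item in the ball of radius $1/M$ about any point of $\Gamma_t$, the domain $\D_t$ agrees after a rigid motion with $\{x^3<\psi(x^1,x^2)\}$, where $\|\psi\|_{H^s(\R^2)}\le M$.
\end{itemize}
With $\theta$ the Euclidean second fundamental form of $\Gamma_t$, we set:
\begin{gather*}
\M_s(t)=\K_s(t)+\|1/\sigma\|_{L^\infty(\D_t)}+\|1/a\|_{L^\infty(\Gamma_t)},\\
\E_r(t)=2+\|V\|_{H^r(\D_t)}+\|\theta\|_{H^{r-2}(\Gamma_t)},\qquad
\|\sigma(t)\|_{(r)}=\sum_{k\le r}\|\pa^k\sigma\|_{L^2(\D_t)} .
\end{gather*}
Here $\pa$ is the spacetime gradient, and $\M_s=\infty$ if \eqref{taylor} fails. Our main result is:

\begin{theorem}\label{main}
Let $5/2<s<s_0\le3$ and $M_0>0$. There are $T_*>0$ and $C$, depending only on $M_0,s,s_0$, the metric and the equation of state, with the following property. If a solution on $[0,T]$, $T\le T_*$, satisfies
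\[
\M_{s_0}(0)+\|\sigma(0)\|_{(3)}\le M_0,
\]
then for $0\le t\le T$ and every integer $r\ge3$:
\begin{equation}\label{mainest}
\M_s(t)+\|\sigma(t)\|_{(3)}\le C,\qquad \E_r(t)\le C_r\,\E_r(0).
\end{equation}
The constant $C_r$ depends in addition on $r$ and on an upper bound for $\E_3(0)$.
\end{theorem}

Since $\M_3(0)$ controls both $\|\sigma(0)\|_{(3)}$ and $\E_3(0)$, the case $s_0=3$ is a closed estimate in $H^3$ with no loss of derivatives. In Theorem \ref{cont} we show more precisely that the bounds for $\E_r$ last as long as $\M_s$ stays bounded for one $s>5/2$. Nevertheless, the three derivatives on the initial enthalpy cannot be reduced:

\begin{theorem}\label{ill}
Let $\eta=1$. There is a static spacetime containing a static convex liquid body which satisfies \eqref{taylor} and has the following property. For every $s\in(5/2,3)$ there are times $T_j\to0$ and smooth compatible irrotational data, whose velocity, enthalpy and boundary converge in $H^s$ to those of the static body, such that any solutions on $[0,T_j]$ with these data satisfy
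\[
\sup_{0\le t\le T_j}\K_s(t)\longrightarrow\infty .
\]
\end{theorem}

Neither theorem relies on an existence result; see Remark \ref{inflation} for the relation to norm inflation. We do not construct rough solutions. For $s_0<3$ we also do not know whether the arbitrarily small loss from $s_0$ to $s$ in \eqref{mainest} can be removed.

Both theorems come from one observation. A surface wave of frequency $\lambda$ behaves like a solution of $y''+a\lambda y=0$, where primes are material derivatives. The usual energy for this equation requires $a'\in L^1_tL^\infty_x$, and the need for a pointwise bound on $a'$ is the reason given in \cite{LZ} for the extra half derivative. We show instead that $a'\in H^1(\Lambda)$, using the hidden boundary regularity of waves \cite{LLT}. We then mollify $a$ on the time scale $\lambda^{-1/2}$, following Colombini--De Giorgi--Spagnolo \cite{CDS}, and correct the energy as Tarama \cite{Ta} did for Zygmund coefficients (see also \cite{CDFM}). The use of the Dirichlet--Neumann operator to evolve the curvature follows \cite{SZ}.

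Below $H^3$, a small sound wave of frequency $2\sqrt\lambda$ which focuses at a boundary point modulates $a$ strongly enough to cause resonance. This interaction of acoustic and gravity waves is known in fluid mechanics \cite{K,KA}, and resonant coefficients also underlie the linear counterexamples of \cite{CDS}.

\section{Definitions and assumptions}

We fix $s\in(5/2,3)$. In Sections \ref{sec:ell}--\ref{sec:ho} and in the appendices we assume:
\begin{equation}\label{apriori}
\M_s(t)\le M\quad\text{for }0\le t\le T .
\end{equation}
Constants in $\lesssim$ depend on $M$, $g$, the equation of state and the Sobolev indices. By \eqref{apriori}, $V$ stays in a compact subset of the future cone. We write:
\[
A=1+\|\sigma(0)\|_{(3)},\qquad B=\sup_{[0,T]}\E_3 .
\]

\subsection{The material derivative and the acoustic metric}
Greek indices run over $0,\dots,3$ and Latin indices over $1,2,3$. Let
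\[
h=\sigma-\sigma_0,\qquad D=V/V^0=\pa_t+v^i\pa_i,\qquad \omega=dV .
\]
Derivatives act on tensors componentwise, and $F$ denotes any smooth function of $(t,x,V)$. The first equation in \eqref{euler} says that $\omega(D,\cdot)=0$. Hence $\omega$ is Lie transported by $D$, and:
\begin{equation}\label{mom}
DV_\mu=D^\nu\pa_\mu V_\nu=-\frac{\pa_\mu h}{2V^0}+F .
\end{equation}
The second equation is $m^{\mu\nu}\pa_\mu V_\nu=F$, where $m^{\mu\nu}=g^{\mu\nu}-2e'(\sigma)V^\mu V^\nu$. For a covector $\xi$ we write:
\begin{equation}\label{split}
m(\xi,\xi)=-\alpha\,\xi(D)^2+2\beta^i\xi(D)\xi_i+\gamma^{ij}\xi_i\xi_j .
\end{equation}
Here $\alpha=-m^{00}>0$. The form $\gamma$ is positive definite whatever the size of $v$, because a covector which annihilates $V$ is spacelike. By \eqref{mom} and \eqref{split}:
\begin{equation}\label{mass}
2V^0\gamma^{ij}\pa_iV_j=2\beta^i\pa_ih-\alpha Dh+F .
\end{equation}
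The quantities $V_1,V_2,V_3,h$ determine $V$ smoothly. Therefore \eqref{mom} and \eqref{mass} express time derivatives of $V$ through space derivatives, and $\pa V$ is bounded.

\subsection{The free boundary}
Let $\Pi_i^j=\delta_i^j-n_in^j$ and $Z_i=\Pi_i^j\pa_j$, so that $\theta=Zn$. The norm of $\theta$ in $\E_r$ is $\sum_{k\le r-2}\|Z^k\theta\|_{L^2}$. Applied to a tensor, $\Pi$ acts on every index. The fields $D,Z_1,Z_2,Z_3$ span $T\Lambda$, and we call them \emph{tangential}. We denote by $\la\cdot,\cdot\ra$ the inner product of $L^2(\Gamma_t)$. Then:
\begin{equation}\label{transport}
\frac d{dt}\la\phi,\zeta\ra=\la D\phi,\zeta\ra+\la\phi,D\zeta\ra+\la\varkappa\phi,\zeta\ra,\qquad\varkappa=Z_iv^i .
\end{equation}

\subsection{Sobolev spaces}
We cover $\Gamma_t$ by boundedly many graphs $\psi_j$ over discs $U_j$, as in the definition of $\K_s$. These charts define the norm $|\cdot|_\tau$ of $H^\tau(\Gamma_t)$ for $|\tau|\le2$. Norms written $\|\cdot\|$ are taken over $\D_t$ unless another set is indicated, and negative spaces are defined by duality. Put:
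\[
Y_\tau=2+\|V\|_{H^\tau}+\sum_j\|\psi_j\|_{H^\tau(U_j)} .
\]
We call $(r,d)$ \emph{admissible} if either $r\ge3$ is an integer and $d=0$, or $r=3$ and $0<d<3-s$. In the second case all constants are locally uniform in $d$. Lower order terms will be bounded by:
\[
\Lo_3=1,\qquad \Lo_r=Y_r^{\vartheta}\quad(r\ge4),
\]
where $\vartheta=\vartheta(r,s)<1$ is close enough to $1$. Appendix \ref{app:sob} lists the standard inequalities that we use.

\subsection{Remainder terms}
We use three classes of expressions.
\begin{itemize}
\item $P_K$, $K\geq1$, is a sum of terms $G(t,x,V,\pa V)\prod\pa^{k_i}V$ with $G$ smooth, $k_i\ge2$ and $\sum(k_i-1)\le K-1$.
\item $\Theta_J$, $J\geq0$, is a sum of terms $G(n)\prod Z^{j_i}n$ with $G$ smooth and $\sum j_i\le J$.
\item $\Rr_k$, $k\geq2$, is a sum of terms $P_K\Theta_J$ with $K\le k-1$ and $K+J\le k$.
\end{itemize}
They are estimated in Lemma \ref{rem}, which also gives $Y_r\sim\E_r$. We have $\pa P_K=P_{K+1}$ and $P_KP_{K'}=P_{K+K'-1}$, and $\pa^KF=F_V\pa^KV+P_{K-1}$ for $K\ge2$.

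Let $\Box=m^{\mu\nu}\pa_\mu\pa_\nu$. If we apply $m^{\mu\nu}\pa_\nu$ to \eqref{mom}, the second derivatives of $V$ drop out because $m^{\mu\nu}\pa_\mu V_\nu=F$. Together with the transport of $\omega$, this gives:
\begin{equation}\label{wave}
\Box h=P_1,\qquad D\omega=P_1 .
\end{equation}
On $\Lambda$ we have $Dn_i=-n_kZ_iv^k$ and $[D,Z]=P_1\Theta_0Z$, so tangential fields map $\Rr_k$ to $\Rr_{k+1}$. Differentiating $h|_\Lambda=0$ repeatedly, we find:
\begin{equation}\label{tan}
\pa^kh(X_1,\dots,X_k)=\Rr_k\quad\text{on }\Lambda,\quad\text{for tangential }X_1,\dots,X_k .
\end{equation}

\section{Elliptic estimates}\label{sec:ell}

For a spatial one-form $\xi$ we write $\dv\xi=\pa_i(\gamma^{ij}\xi_j)$, $(\curl\xi)_{ij}=\pa_i\xi_j-\pa_j\xi_i$ and $\xi_\perp=\gamma^{ij}n_i\xi_j$.

\begin{lemma}\label{divcurl}
If $0\le d<1/2$, then:
\[
\|\xi\|_{H^{1-d}}\lesssim\|\dv\xi\|_{H^{-d}}+\|\curl\xi\|_{H^{-d}}+\|\xi\|_{L^2}+\min\big(|\xi_\perp|_{1/2-d},\,|\xi(Z)|_{1/2-d}\big).
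\]
\end{lemma}
\begin{proof}
First take a half-space and $\gamma^{ij}=\delta^{ij}$. After subtracting an extension of the boundary data, either the normal or the tangential components of $\xi$ vanish on the boundary. Reflect these oddly and the others evenly. The divergence and curl are then reflected as well, and the estimate follows from the Fourier transform on $\R^3$.

In general, flatten $\Gamma_t$ near a point by an $H^3$ diffeomorphism, built from an $H^3(\R^3)$ extension of $\psi\in H^{5/2}(\R^2)$. Compose with a linear map so that the new coefficients $\tilde\gamma\in H^2$ equal $\delta$ at that point. When cut off to a small ball, $\tilde\gamma-\delta$ is small in $L^\infty\cap W^{1,3}$. By (S2), its contributions to the divergence and to the boundary data can be absorbed. The zeroth order coefficients lie in $H^1\subset L^6$, so they contribute $O(\|\xi\|_{H^{1/2}})$ in $L^2$. We sum over a partition of unity and interpolate, using $1-d>1/2$.
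\end{proof}

The next lemma recovers a symmetric tensor from its trace and its nearly tangential components.

\begin{lemma}\label{alg}
Let $m$ be a symmetric form on covectors and let $m(\xi,\xi)\ne0$. If $S$ is a symmetric $k$-tensor, $k\geq2$, with $\tr_mS=0$, and $S(X_1,\dots,X_{k-1},\cdot)=0$ for all $X_i\in\ker\xi$, then $S=0$.
\end{lemma}
\begin{proof}
Let $X=m(\xi,\cdot)$, which is transverse to $\ker\xi$. Then $m-X\otimes X/m(\xi,\xi)$ lies in $\ker\xi\otimes\ker\xi$. So the trace condition lets us replace any two copies of $X$ by vectors in $\ker\xi$.
\end{proof}

On $\Lambda$ we use this with the acoustic metric and $\ker\xi=T\Lambda$. In $\D_t$ we use it with $\gamma$ and the fields $\tilde Z_i=(\delta_i^j-\tilde n_i\tilde n^j)\pa_j$, where $\tilde n$ is an extension of $n$ with $\|\tilde n\|_{H^2}\lesssim1$. These fields span at least a plane at every point. A smooth family of injective linear maps has a smooth left inverse. Hence the recovery of $S$ is linear, with coefficients smooth in $(t,x,V,\tilde n)$, and it is valid in the spaces listed in (S2).

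Let $L=\pa_i(\gamma^{ij}\pa_j)-1$ and $\fq(\Phi,\Psi)=\int_{\D_t}(\gamma^{ij}\pa_i\Phi\,\pa_j\Psi+\Phi\Psi)\,dx$. We let $\Hh\phi$ solve $L\Phi=0$ with $\Phi|_{\Gamma_t}=\phi$, and set $\N\phi=\pa_\perp\Hh\phi$. Then $\la\phi,\N\zeta\ra=\fq(\Phi,\Hh\zeta)$ for every extension $\Phi$ of $\phi$.

\begin{prop}\label{dn}
The operator $\N$ is self-adjoint on $L^2(\Gamma_t)$, $\N\gtrsim1$, and:
\[
\|\Hh\phi\|_{H^{\tau+1/2}}\lesssim|\phi|_\tau\quad(-\tfrac12\le\tau\le\tfrac32),\qquad
|\N^\tau\phi|_0\sim|\phi|_\tau\quad(|\tau|\le1).
\]
\end{prop}
\begin{proof}
The coercivity of $\fq$ and Lemma \ref{divcurl}, applied to the spatial gradient of $\Phi$, give $H^1$ and $H^2$ estimates for the Dirichlet and Neumann problems. This proves the first estimate for $\tau=3/2$. If $LU=\Hh\phi$ and $U|_{\Gamma_t}=0$, then
\[
\|\Hh\phi\|_{L^2}^2=\la\phi,\pa_\perp U\ra\lesssim|\phi|_{-1/2}\|\Hh\phi\|_{L^2}.
\]
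This is the case $\tau=-1/2$, and we interpolate. Next, $\N:H^{\tau}\to H^{\tau-1}$ is an isomorphism for $\tau=1/2$ and $3/2$, hence for $\tau=1$. The remaining claims follow by interpolation and duality.
\end{proof}

\begin{prop}\label{comm}
For functions $c,\phi,\zeta$ on $\Lambda$ with $D\zeta=0$:
\begin{align}
|[\N,c]\phi|_0&\lesssim|c|_{3/2}|\phi|_{1/2},\label{c1}\\
|[\N,c]\phi|_{1/2}&\lesssim|c|_{2-d}|\phi|_{1/2+d},&&0<d<\tfrac12,\label{c2}\\
|[D,\N]\phi|_{\tau-1}&\lesssim|\phi|_\tau,&&0<\tau<1,\label{c3}\\
\|D\Hh\zeta\|_{H^{\tau+1/2}}&\lesssim|\zeta|_\tau,&&-\tfrac12\le\tau\le\tfrac32 .\label{c4}
\end{align}
\end{prop}
\begin{proof}
Let $\Phi=\Hh\phi$ and let $\tilde c$ extend $c$. Green's formula gives:
\[
\la[\N,c]\phi,\zeta\ra=\la\phi\,\pa_\perp\tilde c,\zeta\ra-\int_{\D_t}E\,\Hh\zeta,\qquad
E=2\gamma^{ij}\pa_i\tilde c\,\pa_j\Phi+\Phi\,\pa_i(\gamma^{ij}\pa_j\tilde c).
\]
For \eqref{c1} take $\tilde c\in H^2$. Then $\phi,\pa_\perp\tilde c\in L^4(\Gamma_t)$ and $E\in L^{3/2}$, while $\|\Hh\zeta\|_{L^3}\lesssim|\zeta|_0$. For \eqref{c2} take $\tilde c\in H^{5/2-d}$. Then $\phi\,\pa_\perp\tilde c\in H^{1/2+d}\cdot H^{1-d}\subset H^{1/2}(\Gamma_t)$. Since $\Phi\in H^{1+d}$, we have $E\in L^2$, while $\|\Hh\zeta\|_{L^2}\lesssim|\zeta|_{-1/2}$.

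Next, $\frac d{dt}\fq(\Phi,\Psi)=\fq(D\Phi,\Psi)+\fq(\Phi,D\Psi)+\fq'(\Phi,\Psi)$, where $\fq'$ has the form of $\fq$ with coefficients $P_1$. Comparing with \eqref{transport}:
\[
\la[D,\N]\phi,\zeta\ra=\fq'(\Hh\phi,\Hh\zeta)-\la\varkappa\N\phi,\zeta\ra .
\]
If $\phi\in H^\tau$ and $\zeta\in H^{1-\tau}$, the gradients of their extensions lie in the dual spaces $H^{\pm(\tau-1/2)}$. This gives \eqref{c3}.

Finally, $\Psi=D\Hh\zeta$ vanishes on $\Gamma_t$, and $\fq(\Psi,U)=-\fq'(\Hh\zeta,U)$ for $U\in H^1_0$. The $H^2$ estimate gives \eqref{c4} for $\tau=3/2$. For $\tau=-1/2$, choose $U$ with $LU=\Psi$ and integrate by parts in $\fq'$. This yields $\|\Psi\|_{L^2}^2\lesssim|\zeta|_{-1/2}\|U\|_{H^2}\lesssim|\zeta|_{-1/2}\|\Psi\|_{L^2}$, and we interpolate.
\end{proof}

\section{Estimates for the acoustic wave equation}

For $I=[t_0,t_1]\subset[0,T]$, let $\Lambda_I$ be the part of $\Lambda$ over $I$. The normal $n$ is bounded in $C^{1/2}(\Gamma_t)$, and $Dn$ is bounded. So for each $\epsilon>0$ there is a smooth field $n^\epsilon$ on spacetime with $|n^\epsilon-n|\le\epsilon$ on $\Lambda$, whose derivatives are bounded in terms of $M$ and $\epsilon$.

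\begin{lemma}\label{mult}
If $\phi=0$ on $\Lambda$, then for $t\in I$:
\begin{equation}\label{wen}
\|\pa\phi(t)\|_{L^2}\lesssim\|\pa\phi(t_0)\|_{L^2}+\int_{t_0}^t\|\Box\phi\|_{L^2} .
\end{equation}
Without any boundary condition:
\begin{equation}\label{rellich}
\|\pa\phi\|_{L^2(\Lambda_I)}\lesssim\|(D\phi,Z\phi)\|_{L^2(\Lambda_I)}+\sup_I\big(\|\pa\phi\|_{L^2}+\|\Box\phi\|_{L^2}\big).
\end{equation}
\end{lemma}
\begin{proof}
For a Lipschitz field $X$, the current $Q^\mu=m^{\mu\nu}\pa_\nu\phi\,X\phi-\frac12X^\mu m(d\phi,d\phi)$ has divergence $\Box\phi\,X\phi+O(|\pa\phi|^2)$.

For $X=D$, \eqref{split} gives $-2Q^0=\alpha(D\phi)^2+\gamma^{ij}\pa_i\phi\,\pa_j\phi$. The flux through $\Lambda$ vanishes if $\phi|_\Lambda=0$, and \eqref{wen} follows.

For $X=n^{\epsilon}\cdot\nabla$ with $\epsilon=1/2$, the flux is a quadratic form in $d\phi$. On the conormal $n_i(dx^i-v^idt)$ it takes the value $\frac12\gamma(n,n)\,n\cdot n^\epsilon\gtrsim1$. Hence it is at least $c|\pa\phi|^2-C|(D\phi,Z\phi)|^2$, which gives \eqref{rellich}.
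\end{proof}

\begin{lemma}\label{hcoer}
For $r\ge3$ we have $\|h\|_{(r)}\lesssim\|\pa D^{r-1}h\|_{L^2}+\Lo_r$.
\end{lemma}
\begin{proof}
Let $S_k$ be the spatial $k$-tensor obtained by inserting $D$ in $r-k$ slots of $\pa^rh$. The tensors $S_0,S_1$ are given by $\pa D^{r-1}h$ up to $P_{r-1}$. For $k\ge2$, \eqref{split} and \eqref{wave} give:
\[
\tr_\gamma S_k=O(|S_{k-1}|+|S_{k-2}|)+P_{r-1}.
\]
Let $\xi$ be the spatial one-form obtained from $\pa^{r-1}h$ by inserting $r-k$ copies of $D$ and $k-2$ fields $\tilde Z$. Its spatial gradient is $S_k(\tilde Z,\dots,\tilde Z,\cdot,\cdot)$ up to $O((1+|\nabla\tilde n|)|P_{r-1}|)$. This error is $O(\Lo_r)$ in $L^2$, by \eqref{B3} and $L^6\cdot L^3\subset L^2$. Thus $\curl\xi$ is of lower order, and $\dv\xi$ is controlled by $S_{k-1}$ and $S_{k-2}$. By \eqref{tan} and \eqref{B3}, $|\xi(Z)|_{1/2}\lesssim\Lo_r$. Lemmas \ref{divcurl} and \ref{alg} now bound $S_k$, by induction on $k$.
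\end{proof}

The second estimate below is linear in $A$, and does not involve the $H^3$ norms of the velocity or of the boundary.

\begin{prop}\label{acoustic}
For $r\ge3$ and $t\in I$:
\begin{equation}\label{ac1}
\|h(t)\|_{(r)}\lesssim Y_r(t_0)+\int_{t_0}^tY_r+\Lo_r(t),\qquad \|\pa^rh\|_{L^2(\Lambda_I)}\lesssim\sup_IY_r .
\end{equation}
Moreover:
\begin{equation}\label{ac2}
\sup_{[0,T]}\|h\|_{(3)}+\|D\pa^2h\|_{L^2(\Lambda)}\lesssim A .
\end{equation}
\end{prop}
\begin{proof}
By \eqref{wave}, $\Box D^{r-1}h=P_r$. Since $D^{r-1}h=0$ on $\Lambda$, the first part of \eqref{ac1} follows from \eqref{wen} and Lemma \ref{hcoer}.

Let $S=\pa^rh$ and let $X_1,\dots,X_{r-1}$ be tangential. Form $X_i^\epsilon$ by replacing $n$ with $n^\epsilon$, and put $\phi=\pa^{r-1}h(X_1^\epsilon,\dots,X_{r-1}^\epsilon)$. Then $\|\pa\phi\|_{L^2}+\|\Box\phi\|_{L^2}\le C_\epsilon Y_r$, and on $\Lambda$:
\[
\pa\phi=S(X_1,\dots,X_{r-1},\cdot)+O(\epsilon|S|)+O_\epsilon(|P_{r-1}|).
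\]
By \eqref{tan}, the tangential components of the first term are $\Rr_r$. Therefore \eqref{rellich} and \eqref{B2} give:
\[
\|S(X_1,\dots,X_{r-1},\cdot)\|_{L^2(\Lambda_I)}\le C\epsilon\|S\|_{L^2(\Lambda_I)}+C_\epsilon\sup_IY_r .
\]
Since $\tr_mS=P_{r-1}$, Lemma \ref{alg} and a small choice of $\epsilon$ complete the proof of \eqref{ac1}.

For \eqref{ac2} let $\mathcal G=|\pa^3h|+(1+|\pa^2V|)(1+|\pa^2h|)$. As $\pa^2V$ is bounded in $L^3$, we have $\|\mathcal G\|_{L^2}\lesssim1+\|h\|_{(3)}$. By \eqref{mom}:
\[
|D\pa V|\lesssim1+|\pa^2h|,\qquad |D\pa^2V|\lesssim\mathcal G .
\]
Applying $D\pa$ to $\Box h=P_1$ therefore gives $|m^{\mu\nu}D\pa\pa_\mu\pa_\nu h|\lesssim\mathcal G$. Hence $|\Box(\pa^2h(D,X^\epsilon))|\le C_\epsilon\mathcal G$ for tangential $X$. Again by \eqref{mom}, $D^2h-\pa^2h(D,D)$ is a smooth function of $(t,x,V,\pa h)$, so $|\Box D^2h|\lesssim\mathcal G$. Now \eqref{wen}, Lemma \ref{hcoer} and Gr\"onwall's inequality give $\|h\|_{(3)}\lesssim A$.

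Finally we repeat the boundary argument with $S=D\pa^2h$ and $\phi=\pa^2h(D,X^\epsilon)$. The interior terms are now bounded by $C_\epsilon A$, and $\tr_mS=P_2$. For tangential $X_1,X_2$, apply $X_1$ to the identity $\pa^2h(D,X_2)=-(X_2v^i)\pa_ih$ on $\Lambda$. This gives:
\[
|S(X_1,X_2)|\lesssim(1+|\theta|)(1+|\pa^2h|)+|\pa^2V|,
\]
which is $O(A)$ in $L^2(\Gamma_t)$. This proves \eqref{ac2}.
\end{proof}

The coefficient which governs the surface waves is:
\[
\fa=\frac{a}{2(V^0)^2},\qquad \ell=\log\fa .
\]

\begin{cor}\label{ellbd}
We have $\|\ell\|_{L^\infty(\Gamma_t)}+|\ell|_1\lesssim1$, $|\ell|_{3/2}\lesssim A$, and $\|b_0\|_{L^2(0,T)}\lesssim A$, where
\[
b_0=|D\pa^2h|_0+|D^2\ell|_0+|D\ell|_1+B^{-2}|\ell|_2 .
\]
\end{cor}
\begin{proof}
Since $a$ is the length of the spatial gradient of $h$, $\ell$ is a smooth function of $(t,x,V,\pa h)$. The trace and Moser inequalities give the first two claims. They also give $|\ell|_2\lesssim|\pa^3h|_0+B^2$, to which we apply \eqref{ac1}. For tangential $X$:
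\[
|XD\pa h|\lesssim|D\pa^2h|+|\pa^2h|,\qquad |XD\ell|\lesssim|D\pa^2h|+(1+|\pa^2h|)(1+|D\pa h|).
\]
By \eqref{apriori}, $\pa^2h$ is bounded in $L^p(\Gamma_t)$ for some $p>2$. So the last product is $O(1+|D\pa h|_1)$ in $L^2(\Gamma_t)$, and \eqref{ac2} finishes the proof.
\end{proof}

\section{The energy identity on the boundary}

In this section we estimate smooth solutions on $\Lambda_I$ of the linear system:
\begin{equation}\label{sys}
Dy=z+F_1,\qquad Dz=-\N(\fa y)+F_2 .
\end{equation}
The norms we use are:
\begin{equation}\label{Sdef}
\Ss=|y|_{-d}+|z|_{-1/2-d},\qquad \mathcal F=|F_1|_{-d}+|F_2|_{-1/2-d} .
\end{equation}
Let $b$ be $A$ plus the Hardy--Littlewood maximal function of $b_01_{[0,T]}$. Then $b\ge A$, $b\gtrsim b_0$ and:
\begin{equation}\label{bL2}
\|b\|_{L^2(0,T)}\lesssim A .
\end{equation}
From now on $\mu$ denotes a frequency. In this section it ranges over $1,2,4,\dots$, and we put:
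\[
\lambda=\mu^2,\qquad b_\mu=|I|^{-1}+b\sqrt{\log\min(2\mu,B)} .
\]

\begin{lemma}\label{moll}
On each half of $I$ there are smooth functions $\ell_\mu$ with $\|\ell_\mu\|_{L^\infty(\Gamma_t)}+|\ell_\mu|_1\lesssim1$ and $|\ell_\mu|_{3/2}\lesssim A$, such that, pointwise:
\[
|D\ell_\mu|\lesssim\mu,\qquad \mu|\ell-\ell_\mu|+\mu^{-1}|D^2\ell_\mu|+\mu^{-1}|D\ell_\mu|^2\lesssim b_\mu .
\]
\end{lemma}
\begin{proof}
Identify the surfaces $\Gamma_t$ by the flow of $D$, so that $D=\pa_t$. By (S5) this preserves the norms used here. If $\mu<|I|^{-1}$, take $\ell_\mu=0$. Otherwise fix $k\in C_c^\infty(0,\frac12)$ with $\int k=1$ and $\int\tau k\,d\tau=0$, and let
\[
\ell_\mu(t)=\int k(\tau)\,\ell(t\pm\tau/\mu)\,d\tau,
\]
with the plus sign on the first half of $I$ and the minus sign on the second. Only the last estimate needs proof.

Let $\rho$ be one of $\mu(\ell-\ell_\mu)$, $\mu^{-1}D^2\ell_\mu$ and $D\ell_{2\mu}-D\ell_\mu$. Each is $\mu$ times the integral of $\ell(t\pm\tau/\mu)$ against a fixed measure whose moments of order $0$ and $1$ vanish. That measure has a bounded density on $[0,\frac12]$, apart from a possible atom at $0$. Integrating by parts twice, once or not at all, we get:
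\[
\mu|\rho|_0+|\rho|_1+(\mu B^2)^{-1}|\rho|_2+\mu^{-1}|\rho|_{3/2}\lesssim b .
\]
Apply (S4) with $(\nu,\tau)=(\mu B^2,2)$ and with $(\nu,\tau)=(2\mu^2,3/2)$. The result is $|\rho|\lesssim b_\mu$.

It remains to bound $D\ell_\mu$. If $\mu\le2b_\mu$, then $|D\ell_\mu|^2\lesssim\mu^2\lesssim\mu b_\mu$. Otherwise we telescope from the dyadic number in $[b_\mu,2b_\mu)$. Since $b_\mu$ is nondecreasing in $\mu$, this gives $|D\ell_\mu|\lesssim b_\mu(1+\log(\mu/b_\mu))\lesssim\sqrt{\mu b_\mu}$.
\end{proof}

\begin{prop}\label{surf}
Solutions of \eqref{sys} satisfy
\[
\sup_I\Ss\le Ce^{C\mathcal B}\Big(\Ss(t_0)+\int_I\mathcal F\Big)
\]
in each of the following cases:
\begin{enumerate}
\item[(a)] $d=0$ and $\mathcal B=\sqrt{\log B}\int_Ib$;
\item[(b)] $d=d_0+\epsilon t$ lies in $(0,1/2)$ for $0\le t\le1$, with $\epsilon>0$, and $\mathcal B=\int_Ib^2$.
\end{enumerate}
In case (b), $C$ also depends on $d_0$ and $\epsilon$.
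\end{prop}
\begin{proof}
It suffices to treat each half of $I$.

\emph{Localization.} Let $R=(1+\N/\lambda)^{-1}$ and $\Delta_\mu=R^2(1-R)$. By Proposition \ref{dn} and the spectral theorem, for $|\tau|,|\tau'|\le1$:
\begin{align}
\sum_\mu\lambda^{2(\tau-\tau')}|\Delta_\mu\phi|_{\tau'}^2&\sim|\phi|_\tau^2&&\text{if }-1<\tau'-\tau<2,\label{sq1}\\
\sum_\mu\lambda^{2(\tau-\tau')}|R\phi|_{\tau'}^2&\lesssim|\phi|_\tau^2&&\text{if }0<\tau'-\tau<1 .\label{sq2}
\end{align}
Also $|R\phi|_{\tau'}\lesssim\lambda^{\tau'-\tau}|\phi|_\tau$ if $0\le\tau'-\tau\le1$. The functions $y_\mu=\Delta_\mu y$ and $z_\mu=\Delta_\mu z$ satisfy:
\begin{gather*}
Dy_\mu=z_\mu+G_1,\qquad Dz_\mu=-\fa\N y_\mu+G_2,\\
G_1=\Delta_\mu F_1+[D,\Delta_\mu]y,\qquad G_2=\Delta_\mu F_2+[D,\Delta_\mu]z+[\fa,\N\Delta_\mu]y .
\end{gather*}
The commutator of an operator $X$ with a polynomial in $R$ is a combination of terms $\lambda^{-1}R^j[X,\N]R^k$ with $j,k\ge1$. Moreover $\N\Delta_\mu=\lambda R(1-R)^2$. So \eqref{c1} and \eqref{c3} give, for a fixed $\tau$ with $0<\tau<\frac12-\max d$:
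\begin{gather*}
|[D,\Delta_\mu]y|_{1/2}+\mu|[D,\Delta_\mu]y|_0+A^{-1}|[\fa,\N\Delta_\mu]y|_0\lesssim|Ry|_{1/2},\\
|[D,\Delta_\mu]z|_0\lesssim\lambda^{-\tau}|Rz|_\tau .
\end{gather*}
With $G_\mu=|G_1|_{1/2}+\mu|G_1|_0+|G_2|_0$, we conclude from \eqref{sq1} and \eqref{sq2} that:
\begin{equation}\label{Gsum}
\sum_\mu\lambda^{-1-2d}G_\mu^2\lesssim(A\Ss+\mathcal F)^2 .
\end{equation}

\emph{The corrected energy.} Let $c=e^{\ell_\mu/4}$, and define:
\[
\tilde y=cy_\mu,\qquad \tilde z=c^{-1}\big(z_\mu+\tfrac14(D\ell_\mu)y_\mu\big),\qquad e_\mu=\la\N\tilde y,\tilde y\ra+|\tilde z|_0^2 .
\]
A direct calculation gives $D\tilde y=c^2\tilde z+cG_1$ and:
\begin{multline*}
D\tilde z=-c^2\N\tilde y+c^2[\N,c]y_\mu+c^3(1-e^{\ell-\ell_\mu})\N y_\mu\\
+c^{-1}\Big(\big(\tfrac14D^2\ell_\mu-\tfrac1{16}(D\ell_\mu)^2\big)y_\mu+G_2+\tfrac14(D\ell_\mu)G_1\Big).
\end{multline*}
The leading terms cancel in the derivative of $e_\mu$. Put $e_\mu^*=\lambda|y_\mu|_0^2+\lambda^{-1}|\N y_\mu|_0^2+|z_\mu|_0^2$. By Lemma \ref{moll}, \eqref{transport}, \eqref{c1} and \eqref{c3}:
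\begin{equation}\label{emu}
\frac{d}{dt}e_\mu\lesssim b_\mu e_\mu^*+G_\mu\sqrt{e_\mu} .
\end{equation}

\emph{Summation.} The functions $c^{\pm1}$ are uniformly bounded multipliers on $H^{1/2}(\Gamma_t)$, and $|D\ell_\mu|\lesssim\mu$. Hence:
\[
|y_\mu|_{1/2}^2\lesssim e_\mu\lesssim e_\mu^*,\qquad |z_\mu|_0^2\lesssim e_\mu+\lambda|y_\mu|_0^2 .
\]
By \eqref{sq1}, it follows that:
\[
E:=\sum\lambda^{-1-2d}e_\mu\sim\sum\lambda^{-1-2d}e_\mu^*\sim\Ss^2 .
\]
The same spectral calculation shows that the two sums stay comparable if we insert the slowly varying factor $\log2\mu$ in both.

In case (a), \eqref{Gsum} and \eqref{emu} give $E'\lesssim(|I|^{-1}+b\sqrt{\log B})E+\mathcal F\sqrt E$. In case (b), the weights contribute $-4\epsilon\sum\lambda^{-1-2d}e_\mu\log\mu$ to $E'$. We use $b\sqrt{\log2\mu}\le\epsilon'\log2\mu+b^2/\epsilon'$ with $\epsilon'$ small, and obtain $E'\lesssim(|I|^{-1}+b^2)E+\mathcal F\sqrt E$. In both cases Gr\"onwall's inequality finishes the proof.
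\end{proof}

\section{The higher-order equations}\label{sec:ho}

We now derive \eqref{sys} from Euler's equations. Let $(r,d)$ be admissible. For a string $\mathbf i=(i_1,\dots,i_r)$ of spatial indices, put:
\[
w_j=\pa_{\mathbf i}V_j,\qquad q=\frac{\pa_{\mathbf i}h}{2V^0},\qquad \varrho=\alpha q+2\beta^jw_j,\qquad f=n_kZ_{i_1}\cdots Z_{i_r}x^k .
\]
These are tensors in $\mathbf i$, and $\Pi$ acts on the indices $\mathbf i$. Differentiating \eqref{mom} and \eqref{mass} gives:
\begin{equation}\label{lin}
Dw_j+\pa_jq=P_r,\qquad \dv w+D\varrho=P_r .
\end{equation}
In a chart, the chain rule gives, with $x'=(x^1,x^2)$:
\begin{equation}\label{fpsi}
f=n_3\,\pa^r\psi(Z_{i_1}x',\dots,Z_{i_r}x')+\sum_{1\le J\le r-2}\Theta_J\Theta_{r-1-J} .
\end{equation}
We define $\hat z$ and $\hat\varrho$ on $\Gamma_t$ by duality:
\[
\la\hat z,\zeta\ra=\int_{\D_t}\gamma^{jk}w_j\,\pa_k\Hh\zeta,\qquad \la\hat\varrho,\zeta\ra=\int_{\D_t}\varrho\,\Hh\zeta .
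\]
Our unknowns are:
\begin{equation}\label{yz}
y=V^0f+\Pi\hat\varrho,\qquad z=\Pi\hat z .
\end{equation}
Since $\varrho=\pa_{i_1}P_{r-1}+P_{r-1}$, \eqref{B3} gives $\|\varrho\|_{H^{s-3}}\lesssim\Lo_r$. With Proposition \ref{dn} and \eqref{B2}, we get:
\begin{equation}\label{yzbd}
|\hat\varrho|_0\lesssim\Lo_r,\qquad |\hat\varrho|_{1/2-d}+|\hat z|_{-1/2-d}+\Ss\lesssim Y_{r-d} .
\end{equation}

\begin{prop}\label{eqs}
The unknowns \eqref{yz} satisfy \eqref{sys}, with:
\[
\mathcal F\lesssim\begin{cases}
AY_3+|\pa^3h|_0,&r=3,\ d=0,\\
BY_r+|\pa^rh|_0,&r\ge4,\ d=0,\\
b\,Y_{3-d},&r=3,\ d>0 .
\end{cases}
\]
\end{prop}
\begin{proof}
We write $O_\tau$ for a term bounded by $CY_{r-d}$ in $H^\tau(\Gamma_t)$. Let $D\zeta=0$ and $\Phi=\Hh\zeta$. By \eqref{lin}:
\begin{align*}
\la\hat z,\zeta\ra&=\la w_\perp,\zeta\ra-\int\Phi\dv w=\la w_\perp,\zeta\ra+\frac d{dt}\la\hat\varrho,\zeta\ra+\int(P_r\Phi+P_rD\Phi),\\
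\frac d{dt}\la\hat z,\zeta\ra&=-\la q,\N\zeta\ra+\int(P_r\Phi+P_r\nabla\Phi+P_r\nabla D\Phi).
\end{align*}
By \eqref{transport}, Proposition \ref{dn}, \eqref{c4} and \eqref{B2}, this means:
\begin{equation}\label{weak}
\hat z=w_\perp+D\hat\varrho+O_{-d},\qquad D\hat z=-\N q+O_{-1/2-d} .
\end{equation}

\emph{The first equation.} We have $Dx^k=v^k$ and $[D,Z]=P_1\Theta_0Z$. In $[D,Z_{i_1}\cdots Z_{i_r}]x^k$, the only term outside $\Rr_r$ has the form $Z^{r-1}(P_1\Theta_0)\,Zx^k$, and $n_k$ annihilates it. Hence $Df=n_k\Pi\pa^rv^k+\Rr_r$.

Regard $v$ as a function of $(t,x,V_1,V_2,V_3,h)$. A variation of $V$ which fixes $h$ has the form $\delta V_j(dx^j-v^jdt)$, so $\pa v^k/\pa V_j=\gamma^{kj}/V^0$. Therefore $\gamma^{kj}w_j=V^0\pa_{\mathbf i}v^k+F\pa_{\mathbf i}h+P_{r-1}$. By \eqref{tan}:
\[
\Pi w_\perp=D(V^0f)+\Rr_r .
\]
The entries of $\Pi$ and $D\Pi$ are multipliers by (S2). So \eqref{weak} gives $Dy=z+O_{-d}$.

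\emph{The second equation.} Expand $Z_{i_1}\cdots Z_{i_r}h=0$ and use $\pa_kh=-an_k$. This gives:
\[
\Pi\pa^rh=af+H,\qquad H=\sum_{2\le K\le r-1}\pa^Kh\,\Theta_{r-K} .
\]
Thus $\Pi q=\fa y-\fa\Pi\hat\varrho+H/(2V^0)$. By \eqref{weak} and \eqref{yzbd}:
\[
|F_2|_{-1/2-d}\lesssim Y_{r-d}+|H|_{1/2-d}+|[\N,\Pi]q|_{-1/2-d} .
\]

Suppose that $d=0$. The commutator is $O(|\pa^rh|_0)$ by the dual of \eqref{c1}. For $H$ we use $W^{1,4/3}(\Gamma_t)\subset H^{1/2}(\Gamma_t)$, so we must bound $\pa^Kh\,\Theta_{r+1-K}$ in $L^{4/3}$ for $2\le K\le r$. If $K=r$, the bound is $|\pa^rh|_0$, since $\Theta_1$ is bounded in $L^4$. If $K<r$, \eqref{B1} gives the bound $\|h\|_{(K+1)}Y_{r+2-K}$. This is $O(AY_3)$ when $r=3$, and $O(Y_3Y_r)$ in general by \eqref{convex}.

Suppose that $d>0$, so $r=3$. By (S2), $|H|_{1/2-d}\lesssim|\pa^2h|_{1/2}|\Theta_1|_{1-d}\lesssim AY_{3-d}$. By Lemma \ref{alg}, the spatial part of $\pa^3h$ is determined by $Z\pa^2h$ and by its $\gamma$-trace, which is $O(|D\pa^2h|)+P_2$. Hence $|q|_{-1/2}\lesssim A+b_0\lesssim b$. The dual of \eqref{c2} then bounds the commutator by $bY_{3-d}$.
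\end{proof}

\section{Energy estimates for solutions of Euler's equations}

We first prove the estimates under the assumption \eqref{apriori}, and then recover that assumption for a short time.

\begin{theorem}\label{cont}
Let $5/2<s<3$ and suppose that $\M_s\le M$ on $[0,T]$. Then $\sup_{[0,T]}\|\sigma\|_{(3)}\le CA$, and $B=\sup_{[0,T]}\E_3$ satisfies:
\begin{equation}\label{logB}
\log B\le\log\E_3(0)+C+CA\sqrt{T\log B},
\end{equation}
where $C=C(M,s)$. In particular $B$ is bounded in terms of $M$ and $\E_3(0)$. For every integer $r\ge3$:
\begin{equation}\label{tame}
\sup_{[0,T]}\E_r\le C\big(r,s,M,\E_3(0)\big)\,\E_r(0).
\end{equation}
\end{theorem}

We begin by showing that the quantities estimated so far control all derivatives.

\begin{lemma}\label{coer}
If $(r,d)$ is admissible, then $Y_{r-d}\lesssim\Ss+\|h\|_{(r)}+\|\omega\|_{H^{r-1-d}}+\Lo_r$.
\end{lemma}
\begin{proof}
By \eqref{fpsi}, \eqref{yzbd} and \eqref{B3}, $\|\psi_j\|_{H^{r-d}}\lesssim|y|_{-d}+\Lo_r$. To bound $V$, write $\mathbf i=(l,\mathbf i')$ and $U^k=\gamma^{jk}\pa_{\mathbf i'}V_j$. Then $\gamma^{jk}w_j=\pa_lU^k+P_{r-1}$, and $\pa_kU^k=O(|\pa^rh|)+P_{r-1}$ by \eqref{mass}. Integrating by parts twice:
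\[
\int_{\D_t}\pa_lU^k\pa_k\Hh\zeta=\la(n_k\pa_l-n_l\pa_k)U^k,\zeta\ra+\int_{\D_t}\pa_kU^k\,\pa_l\Hh\zeta .
\]
Apply $\Pi$, which annihilates the term with $n_l$, and let $\xi_j=\pa^{r-1}V_j(\tilde Z,\dots,\tilde Z)$. We obtain:
\[
|z-Z\xi_\perp|_{-1/2}\lesssim\|h\|_{(r)}+\Lo_r+\|P_{r-1}\Theta_1\|_{L^{4/3}(\Gamma_t)}\lesssim\|h\|_{(r)}+\Lo_r .
\]
By (S3), this bounds $|\xi_\perp|_{1/2-d}$. As in Lemma \ref{hcoer}, derivatives which fall on $\tilde Z$ contribute $O(\Lo_r)$ in $L^2$. So $\dv\xi$ and $\curl\xi$ are controlled in $H^{-d}$ by $\pa^rh$ and $\pa^{r-1}\omega$, and Lemma \ref{divcurl} bounds $\|\xi\|_{H^{1-d}}$.

The spatial tensor $\pa_{\mathbf i}V_j$ is symmetric in all $r+1$ indices up to $\pa^{r-1}\omega$, and its trace is controlled by \eqref{mass}. Lemma \ref{alg}, applied to its symmetrization, bounds it in $H^{-d}$. Finally, $V_0$ is a function of $t,x,V_j$ and $h$.
\end{proof}

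The vorticity is estimated from \eqref{wave}. For admissible $(r,d)$:
\begin{equation}\label{vort}
\|\omega(t)\|_{H^{r-1-d}}\lesssim Y_{r-d}(t_0)+\int_{t_0}^tY_{r-d} .
\end{equation}
If $d=0$, this follows from $D\pa^{r-1}\omega=P_r$. If $d>0$, we integrate $D\omega=P_1$ along the flow and use (S5) with Moser's inequality.

\begin{proof}[Proof of Theorem \ref{cont}]
The bound for $\sigma$ is \eqref{ac2}. Let $A_3=A$ and $A_r=B$ for $r\ge4$. Suppose that $\sqrt{\log B}\int_Ib\le1$. We combine Lemma \ref{coer} with Propositions \ref{acoustic}, \ref{surf}(a), \ref{eqs} and \eqref{vort}. After absorbing $\Lo_r$, we get:
\[
\sup_IY_r\le CY_r(t_0)+C\big(A_r|I|+|I|^{1/2}\big)\sup_IY_r .
\]
If $A_r|I|$ is small enough, $\E_r$ therefore grows on $I$ by at most a fixed factor.

For $r=3$, divide $[0,T]$ into intervals on which $\sqrt{\log B}\int_Ib$ is at most a small constant. Then $A|I|$ is small, because $b\ge A$. By \eqref{bL2}, we need $O(1+A\sqrt{T\log B})$ intervals, and this proves \eqref{logB}. Since $A\lesssim\E_3(0)$, it also bounds $B$. For $r\ge4$ we subdivide until $B|I|$ is small, and obtain \eqref{tame}.
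\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $s_0<3$. Fix $s_1\in(s,s_0)$. Let $\mathsf x_t:\D_0\to\D_t$ be the flow of $D$, and set:
\[
\delta(t)=\|\mathsf x_t-\mathrm{id}\|_{H^s(\D_0)}+\|V\circ\mathsf x_t-V(0)\|_{H^s(\D_0)}+\|n\circ\mathsf x_t-n(0)\|_{H^{s-1}(\Gamma_0)} .
\]
This function is continuous and $\delta(0)=0$.

Suppose that $t+\delta(t)\le\delta_0$ on $[0,T']$, where $\delta_0=\delta_0(M_0)$ is small. Then $\mathsf x_t$ extends to a diffeomorphism of $\R^3$ which is close to the identity in $H^s\subset C^1$. So $\Gamma_t$ is still a graph in balls of half the initial radius. The gradient of the graph function is a smooth function of $n$, and is therefore bounded in $H^{s-1}$. Also, $V$ is bounded in $H^s$, and $\sigma$ and $a$ stay close to their initial values along the flow. Hence \eqref{apriori} holds on $[0,T']$ with $M=M(M_0)$.

Let $d(t)=3-s_0+(s_0-s_1)t$. Propositions \ref{surf}(b) and \ref{eqs}, Lemma \ref{coer}, \eqref{ac2} and \eqref{vort} give:
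\[
Y_{3-d(t)}(t)\le C(M_0)\Big(1+\int_0^tb(t')\,Y_{3-d(t')}(t')\,dt'\Big).
\]
By \eqref{bL2} and Gr\"onwall's inequality, $Y_{s_1}\le C(M_0)$ on $[0,T']$. By (S5), $\mathsf x_t$ and $V\circ\mathsf x_t$ are then bounded in $H^{s_1}$, and $n\circ\mathsf x_t$ is bounded in $H^{s_1-1}$. All three have bounded time derivatives, so interpolation gives $\delta(t)\le C(M_0)t^{c}$ for some $c>0$.

For small $T_*$, a continuity argument now shows that \eqref{apriori} holds on $[0,T]$. Theorem \ref{cont} gives the remaining estimates.
\end{proof}

\section{Failure of the estimates below $H^3$}

In this section we prove Theorem \ref{ill}. We take $e$ constant and $\sigma_0=1$, and write $\nabla$ for the Euclidean spatial gradient. Let $\Omega$ be a smooth bounded convex domain which agrees with $\{x^3<0\}$ in $\{|x|<1/4\}$. Choose a smooth function $N:\R^3\to[\frac12,2]$ such that:
\begin{itemize}
\item $N<1$ in $\Omega$, $N>1$ outside $\overline\Omega$, and $dN\ne0$ on $\pa\Omega$;
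\item $N=1+x^3$ for $|x|<1/4$, and $N=2$ for large $|x|$.
\end{itemize}
Let
\[
g=N^2(-dt^2+dx^2).
\]
Then the one-form $V=-dt$ is a static solution in $\Omega$, with $\sigma=N^{-2}$, and it satisfies \eqref{taylor}. For irrotational solutions, \eqref{euler} says that $V$ is closed and divergence free.

Fix $s\in(5/2,3)$ and put $\iota=3-s\in(0,\frac12)$. For $\mu\to\infty$, set:
\[
\lambda=\mu^2,\qquad \kappa=\log\log\mu,\qquad T=\kappa^4\mu^{-2\iota},\qquad \ve=\frac{\kappa}{\mu T}=\kappa^{-3}\mu^{2\iota-1},\qquad \delta=\mu^{-1-\iota/4} .
\]
We write $X\lessapprox X'$ if $X\le C_\epsilon\mu^\epsilon X'$ for every $\epsilon>0$. We fix an even $\chi\in C_c^\infty(-3,3)$ with $\chi=1$ on $[-2,2]$.

\subsection{The sound wave}
Let $k(t)=12\ve(2\mu)^{-6}\chi(t/T)\cos2\mu t$, and define for $0\le t\le T$:
\[
U=\frac{k(t+|x|)-k(t-|x|)}{2|x|},\qquad \varphi=N^{-1}(\pa_t^2-1-\pa_3)\pa_3U .
\]
The function $U$ is a smooth solution of the flat wave equation. It is odd in $t$, even in $x^3$ and supported in $|x|\le4T$. Since $N$ is affine there, $\Box_g\varphi=0$. Also $\varphi(0)=0$, and:
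\begin{equation}\label{phibc}
\varphi_{tt}+\varphi_3=\big((\pa_t^2-1)^2-\pa_3^2\big)\pa_3U=0\quad\text{on }x^3=0 .
\end{equation}
For $\mu|x|\le1$ we write $U$ as the mean of $k'(t+x\cdot\xi)$ over $|\xi|=1$. Using the formula above elsewhere, we get:
\begin{equation}\label{phibd}
|\pa^j\varphi|\lesssim\ve\mu^{j-2}\la\mu x\ra^{-1},\qquad \|\pa^j\varphi\|_{L^2(\R^3)}\lesssim\kappa^{-1}\mu^{j-1-s} .
\end{equation}
On $x^3=0$ we have $\varphi=-\pa_3^2U$. For $|x|\le T$ we have $U=-12\ve(2\mu)^{-6}\sin(2\mu t)\sin(2\mu|x|)/|x|$. Therefore:
\begin{equation}\label{phiplane}
|\nabla_{t,x'}\varphi(t,x',0)|\lesssim\ve\mu^{-2}\la\mu x'\ra^{-1},\qquad \varphi_{t3}(t,0)=-4\ve\cos2\mu t+O(\ve/\mu).
\end{equation}

We will compare the true solution with:
\[
\bar V=-d(t+\varphi),\qquad \bar h=N^{-2}\big((1+\varphi_t)^2-|\nabla\varphi|^2\big)-1,\qquad \bar\D=\{\bar h>0\}.
\]
In $|x|<1/4$ we have $-\pa_3\bar h\sim1$. By \eqref{phiplane}, $|x^3|\lesssim|\bar h|+\ve\mu^{-2}\la\mu x'\ra^{-1}$ there. We also have:
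\[
\bar V\bar h=2N^{-4}(\varphi_{tt}+N^{-1}\varphi_3)+O\big(|\pa\varphi|^2+|\pa\varphi||\pa^2\varphi|\big).
\]
By \eqref{phibc} and \eqref{phibd}, the first term is $O(\ve\mu|x^3|\la\mu x'\ra^{-1})$. Hence:
\begin{equation}\label{defect}
|\bar V\bar h|\lesssim\ve\mu|\bar h|+\ve^2\mu^{-1}\la\mu x'\ra^{-2}\,1_{|x|\le4T} .
\end{equation}

\subsection{The initial data}
Let $\D_0$ be $\Omega$ with the flat part of its boundary replaced by the graph of:
\[
\psi_0=e^{-\kappa/2}\lambda^{-s}\delta^{-1}\chi(|x'|/\delta)\cos\lambda x^1 .
\]
Then $\|\psi_0\|_{H^\tau}\lesssim e^{-\kappa/2}\lambda^{\tau-s}$ for $\tau\ge0$, so $\psi_0\to0$ in $H^s$.

\begin{lemma}\label{data}
There are smooth compatible data $V(0)=-w_0\,dt$ on $\D_0$ with:
\[
\|w_0-1\|_{H^s}\to0,\qquad \|w_0\|_{H^3}\lesssim\mu^\iota/\kappa,\qquad \|w_0-1-\varphi_t(0)\|_{L^2}\lessapprox\ve\mu^{-3} .
\]
\end{lemma}
\begin{proof}
Time derivatives at $t=0$ are computed from $V=-d\phi$, where $\Box_g\phi=0$, $\phi(0)=0$ and $\phi_t(0)=w_0$. The formal series $\phi$ is odd in $t$, so $D^jh(0)=0$ for odd $j$. Let $\mathcal P=N^{-3}\nabla\cdot N^3\nabla$. At $t=0$ we have $\phi_{ttt}=N^{-2}\nabla\cdot(N^2\nabla w_0)$, $v=0$ and $v_t=-\nabla w_0/w_0$. This gives:
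\[
h(0)=N^{-2}w_0^2-1,\qquad D^2h(0)=-2N^{-2}w_0^3\,\mathcal P(1/w_0).
\]
The function $G=\mathcal P\varphi_t(0)=(\varphi_{ttt}+N^{-1}\varphi_{t3})(0)$ vanishes on $x^3=0$, by \eqref{phibc}. We solve:
\[
\mathcal P\Xi=G(x',x^3-\psi_0(x'))\ \text{ in }\D_0,\qquad \Xi=1-1/N\ \text{ on }\Gamma_0 .
\]
Then $w_0=(1-\Xi)^{-1}$ satisfies the compatibility conditions of orders $0$ to $3$.

The domains $\D_0$ are bounded in $H^s$. So the $H^2$ and $H^3$ estimates for the Dirichlet problem with zero boundary data hold uniformly, by the proofs of Proposition \ref{dn} and Lemma \ref{hcoer}. The boundary data extend to $\chi(\lambda x^3)\psi_0/(1+\psi_0)$, whose $H^3$ norm is $O(\lambda^{5/2-s})$. By \eqref{phibd} and interpolation:
\[
\|\Xi\|_{H^\tau}\lesssim\kappa^{-1}\mu^{\tau-s}+\lambda^{5/2-s},\qquad 2\le\tau\le3 .
\]
This gives the first two claims.

Next, $\mathcal P(\Xi-\varphi_t(0))=O(\ve\mu^2|\psi_0|)$. The boundary values of $\Xi-\varphi_t(0)$ are $O(|\psi_0|+|\varphi_t(0,x',0)|)$. By \eqref{phiplane}, both are $\lessapprox\ve\mu^{-3}$ in $L^2$. By duality, as in Proposition \ref{dn}, so is $\|\Xi-\varphi_t(0)\|_{L^2}$. Since $\|\varphi_t^2\|_{L^2}\lesssim\ve^2\mu^{-7/2}$, the third claim follows.

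We impose the remaining conditions in thin boundary layers, as in \cite{RM}. For $j\ge2$, $D^{2j}h(0)$ equals $2N^{-2}w_0\Delta^jw_0$ plus terms involving derivatives of $w_0$ of order less than $2j$. Let $\mathsf d$ be the distance to $\Gamma_0$. We can satisfy the condition of order $2j$, without changing the earlier ones, by adding $c_j\mathsf d^{2j}\chi(\mathsf d/\epsilon_j)$ to $w_0$. Here $c_j$ is smooth and does not depend on $\epsilon_j$. For small $\epsilon_j$ this term has $C^{2j-1}$ norm at most $2^{-j}\mu^{-10}$. The sum of the corrections converges in $C^\infty$ and does not affect the estimates.
\end{proof}

\subsection{Comparison with the sound wave}
Suppose that Theorem \ref{ill} fails for these data. Then along a sequence $\mu\to\infty$ there are solutions on $[0,T]$ with $\K_s$ uniformly bounded. They are irrotational, because $\omega(0)=0$. Let $W=V-\bar V$.

\begin{lemma}\label{close}
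For large $\mu$, $\M_s$ is uniformly bounded on $[0,T]$. Near the origin, $\Gamma_t$ is a graph $x^3=\psi(t,x')$ over $|x'|<1/8$, and:
\begin{equation}\label{closeest}
\|W\|_{L^\infty}+|\nabla W|_0+\|\psi\|_{H^{3/2}}\lessapprox\ve\mu^{-1-\iota/3} .
\end{equation}
\end{lemma}
\begin{proof}
We use a relative energy, in the manner of \cite{Da}. The tensor $\mathcal T=W\otimes W-\frac12g(W,W)g$ is divergence free in $\D$, because $W$ is closed and divergence free. Consider the vector field:
\[
J=1_{\D}\,\mathcal T\bar V+\tfrac12(1_\D-1_{\bar\D})\,\bar h\,\bar V .
\]
Since $h=\bar h-2g(W,\bar V)-g(W,W)$, we have
\[
\mathcal T\bar V+\tfrac12\bar h\bar V=g(W,\bar V)V+\tfrac12h\bar V .
\]
By \eqref{bc}, this field is tangent to $\Lambda$. The function $1_{\bar\D}\bar h$ is Lipschitz. So the divergence of $J$ has no surface terms, and it equals $O(1_\D|W|^2)+\frac12(1_\D-1_{\bar\D})\bar V\bar h$. The flux of $-J$ through a time slice is comparable to:
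\[
Q(t)=\int_{\D_t}|W|^2+\int_{\D_t\triangle\bar\D_t}|\bar h| .
\]
In $|x|<1/4$ we have $-\pa_3\bar h\sim1$. So on each vertical segment, the squared measure of $\D_t\triangle\bar\D_t$ is bounded by a constant times the integral of $|\bar h|$ over that set. By \eqref{defect} and the Cauchy--Schwarz inequality:
\[
Q(t)\lesssim Q(0)+\int_0^t\big(\ve\mu\,Q+\ve^2\mu^{-2}\sqrt Q\big).
\]
Lemma \ref{data} and \eqref{phiplane} give $\sqrt{Q(0)}\lessapprox\ve\mu^{-3}$. As $\ve\mu T=\kappa$, we get $\sqrt Q\lessapprox\ve\mu^{-3}$ on $[0,T]$.

In particular $|\D_t\triangle\Omega|\to0$. The boundaries are uniformly of class $C^{1,1/2}$, so by compactness $\Gamma_t\to\pa\Omega$ in $C^1$, uniformly in $t$. Thus $\psi$ exists and is bounded in $H^s$. By the bound for $Q$ and \eqref{phiplane}:
\[
\|W\|_{L^2}+\|\psi\|_{L^2}\lessapprox\ve\mu^{-3}\le\mu^{2-2s}.
\]
Interpolation with the $H^s$ bounds gives $W\to0$ in $C^1$, so $\sigma$ and $a$ are bounded below. Interpolating to indices slightly above $3/2$ bounds the left side of \eqref{closeest} by $\lessapprox\mu^{(2-2s)(1-3/(2s))}=\mu^{2\iota-2-\iota/s}$. This implies \eqref{closeest}.
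\end{proof}

We can now apply Theorem \ref{cont}. By Lemma \ref{data} and \eqref{B1}, $A\lesssim\mu^\iota/\kappa$, so $A\sqrt T\lesssim\kappa$. Also $\E_3(0)\lesssim\lambda^\iota$. Hence \eqref{logB} gives $B\lessapprox\lambda^\iota$.

From now on $y,z$ are the components $\mathbf i=(1,1,1)$ of \eqref{yz}, with $r=3$ and $d=0$. By \eqref{yzbd}, \eqref{ac1} and Proposition \ref{eqs}:
\begin{equation}\label{small}
\sup_{[0,T]}\Ss\lessapprox\lambda^\iota,\qquad \int_0^T\mathcal F\lesssim(AT+\sqrt T)B\lessapprox\mu^{-\iota}\lambda^\iota .
\end{equation}

\subsection{The resonance}
We test \eqref{sys} against $\zeta=\delta^{-1}\chi(|x'|/\delta)\sin\lambda x^1$, regarded as a function on the graph part of $\Gamma_t$. It satisfies $|\zeta|_\tau\lesssim\lambda^\tau$ for $0\le\tau\le1$. Let $c_0=\min(\iota/12,1-2\iota)>0$.

\begin{lemma}\label{packet}
Uniformly on $[0,T]$:
\begin{gather}
|D\zeta|_0+\mu^{-1}|D\zeta|_{1/2}\lessapprox\ve\mu^{1-c_0},\label{p1}\\
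|(\fa-1-4\ve\cos2\mu t)\zeta|_0+\lambda^{-1}|\N\zeta-\lambda\zeta|_0\lessapprox\ve\mu^{-c_0}.\label{p2}
\end{gather}
\end{lemma}
\begin{proof}
We have $D\zeta=v^1\pa_1\zeta+v^2\pa_2\zeta$. By \eqref{phibd}, \eqref{phiplane} and \eqref{closeest}, $|v^1|+|v^2|\lessapprox\ve\mu^{-1-\iota/3}$ on the graph. Since $\pa v$ is bounded, $|D\zeta|_0+\lambda^{-1}|D\zeta|_1\lessapprox\ve\mu^{1-\iota/3}+1$. This gives \eqref{p1}.

On the support of $\zeta$ we have $|x|\lesssim\delta$. There, by \eqref{phibd}:
\[
\fa=\frac{|\nabla\bar h|}{2(\bar V^0)^2}+O(|W|+|\nabla W|)=1-\varphi_{t3}(t,0)+O\big(|W|+|\nabla W|+|\psi|+\ve^2+\ve\mu\delta\big).
\]
The first part of \eqref{p2} follows from \eqref{phiplane}, \eqref{closeest} and $|\zeta|\lesssim\delta^{-1}$.

For the second part, let $\Phi=\zeta(x')e^{-\lambda(\psi-x^3)}$, cut off at a fixed small depth. Here $\gamma^{ij}=N^{-2}(\delta^{ij}-v^iv^j)$ and $|v|\lesssim\ve/\mu$. Since $e^{\lambda x^3}\sin\lambda x^1$ is harmonic, up to exponentially small terms:
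\begin{gather*}
|L\Phi|\lesssim\lambda^2e^{-\lambda(\psi-x^3)}G(x'),\qquad |\pa_\perp\Phi-\lambda\zeta|\lesssim\lambda G(x'),\\
G=\delta^{-1}1_{|x'|\le3\delta}\big(|\psi|+|\nabla\psi|+\lambda^{-1}|\nabla^2\psi|+(\lambda\delta)^{-1}+\ve^2\mu^{-2}\big).
\end{gather*}
By \eqref{closeest} and the $H^s$ bound for $\psi$, we have $\|G\|_{L^2(\R^2)}\lessapprox\ve\mu^{-\iota/12}$. For $\phi\in L^2(\Gamma_t)$, Green's formula gives $\la\N\zeta-\pa_\perp\Phi,\phi\ra=-\int L\Phi\,\Hh\phi$. By Proposition \ref{dn}, $\Hh\phi\in H^{1/2}$. As a function of the depth $\psi-x^3$ with values in $L^2(dx')$, it therefore lies in $L^p$ for every $2\le p<\infty$. So the integral is $O(\lambda^{1+1/p}\|G\|_{L^2}|\phi|_0)$, which proves \eqref{p2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ill}]
Let $\mathsf y=\la y,\zeta\ra$ and $\mathsf z=\mu^{-1}\la z,\zeta\ra$. We use \eqref{sys}, \eqref{transport}, \eqref{small}, Lemma \ref{packet} and $\ve\mu T=\kappa$. They give a perturbed Mathieu equation:
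\[
\mathsf y'=\mu\mathsf z+E_1,\qquad \mathsf z'=-\mu(1+4\ve\cos2\mu t)\mathsf y+E_2,\qquad \int_0^T(|E_1|+|E_2|)\lessapprox\mu^{-c_0}\lambda^\iota .
\]
The spatial components of $V(0)$ vanish, so $\mathsf z(0)=0$. By \eqref{fpsi} and \eqref{yzbd}, $y(0)$ equals $\pa_1^3\psi_0$ up to $o(\|\psi_0\|_{H^3})+O(1)$ in $L^2$. Hence $\mathsf y(0)\sim e^{-\kappa/2}\lambda^\iota$.

The function $\Upsilon=e^{i\mu t}(\mathsf y+i\mathsf z)$ satisfies:
\[
\Upsilon'=-i\ve\mu\overline\Upsilon-i\ve\mu\big(2\cos(2\mu t)\Upsilon+e^{4i\mu t}\overline\Upsilon\big)+e^{i\mu t}(E_1+iE_2).
\]
By \eqref{small}, $\sup|\Upsilon|+\int_0^T|\Upsilon'|\lessapprox\lambda^\iota$. Let $\Upsilon_+=\operatorname{Re}\Upsilon-\operatorname{Im}\Upsilon$. The first term above contributes $\ve\mu\Upsilon_+$ to $\Upsilon_+'$. We multiply by $e^{-\ve\mu t}$ and integrate the oscillating terms by parts, which bounds their contribution by $\lessapprox\ve\lambda^\iota$. Since $\ve\le\mu^{-c_0}$:
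\[
|e^{-\kappa}\Upsilon_+(T)-\mathsf y(0)|\lessapprox\mu^{-c_0}\lambda^\iota .
\]
Therefore $|\Upsilon(T)|\gtrsim e^{\kappa/2}\lambda^\iota$. On $[T-2\pi/\mu,T]$, the function $\Upsilon$ varies by $o(\lambda^\iota)$ and $e^{i\mu t}$ makes a full turn. So at some time in that interval:
\[
|\mathsf y|\gtrsim e^{\kappa/2}\lambda^\iota .
\]
On the other hand, \eqref{fpsi}, \eqref{yzbd} and the bound for $\K_s$ give $|y|_{-\iota}\lesssim1$. Thus $|\mathsf y|\lesssim|\zeta|_\iota\lesssim\lambda^\iota$ at all times. This is a contradiction, because $\kappa\to\infty$.
\end{proof}

\begin{remark}\label{inflation}
Theorem \ref{ill} shows that smooth data near the static body in $H^s$ cannot all have smooth solutions with a common lifespan and a common $H^s$ bound. Suppose in addition that smooth compatible data satisfying \eqref{taylor} have a $C^\infty$ solution for a short time. (For $\eta$ near $1$, existence in each $H^r$ with $r\ge10$ is \cite[Theorem 1.1]{GL}.) By the proof of Lemma \ref{close} and by Theorem \ref{cont}, for large $j$ our solutions then continue within $[0,T_j]$ as long as $\K_s$ stays below any fixed bound. So $\K_s$ becomes arbitrarily large while they are still smooth.
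\end{remark}

\appendix

\section{Interpolation and Sobolev inequalities}\label{app:sob}

The following facts are standard. Under \eqref{apriori} their constants depend only on $M$, since $\D_t$ is uniformly Lipschitz and can be flattened by $H^3$ diffeomorphisms.

\begin{enumerate}
\item[(S1)] The extension, embedding, interpolation, Gagliardo--Nirenberg and Moser inequalities hold. The trace $H^\tau(\D_t)\to H^{\tau-1/2}(\Gamma_t)$ is bounded and has a bounded right inverse for $\frac12<\tau\le\frac52$. Spatial derivatives map $H^{1-\tau}(\D_t)$ to $H^{-\tau}(\D_t)$ for $0\le\tau<\frac12$.

\item[(S2)] Functions in $L^\infty\cap W^{1,3}(\D_t)$ are multipliers on $H^\tau(\D_t)$ for $-\frac12<\tau\le1$. Functions in $L^\infty\cap H^1(\Gamma_t)$ are multipliers on $H^\tau(\Gamma_t)$ for $|\tau|<1$. On $\Gamma_t$ we have $H^\tau\cdot H^{\tau'}\subset H^{\tau+\tau'-1}$ for $0<\tau,\tau'<1$.

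\item[(S3)] $|\phi|_\tau\sim|Z\phi|_{\tau-1}+|\phi|_0$ for $0<\tau\le2$.

\item[(S4)] If $\nu\ge2\mu\ge2$ and $1<\tau\le2$, then:
\[
\|\phi\|_{L^\infty(\Gamma_t)}\lesssim\mu|\phi|_0+\sqrt{\log(\nu/\mu)}\,|\phi|_1+\nu^{1-\tau}|\phi|_\tau .
\]
To see this, split the Fourier integral in a chart at frequencies $\mu$ and $\nu$.

\item[(S5)] The flow of $D$ preserves $H^\tau(\D_t)$ and $H^\tau(\Gamma_t)$, with equivalent norms, for $0\le\tau\le2$. Indeed, the flow of a field bounded in $H^{\tau'}(\R^3)$, $\tau'>5/2$, is a bounded family of $H^{\tau'}$ diffeomorphisms. These preserve $H^\tau$ for $0\le\tau\le\tau'$, and their restrictions to the boundary have regularity $\tau'-\frac12>2$.
\end{enumerate}

In particular, $P_1$ is bounded in $H^{s-1}(\D_t)$ and $\Theta_0$ in $H^{3/2}(\Gamma_t)$, so both are multipliers as in (S2). Also $\Theta_1$ is bounded in $H^{1/2}(\Gamma_t)\subset L^4(\Gamma_t)$. The norm of $H^{s-2}(\D_t)$ controls those of $L^3(\D_t)$ and of $L^p(\Gamma_t)$ for some $p>2$. Finally, interpolation gives:
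\begin{equation}\label{convex}
Y_{\tau_1}Y_{\tau_2}\lesssim Y_{\tau_0}Y_{\tau_1+\tau_2-\tau_0}\qquad\text{if }0\le\tau_0\le\tau_1,\tau_2 .
\end{equation}

\section{Estimates for remainder terms}

\begin{lemma}\label{rem}
For $K\ge1$ and $J\ge0$:
\begin{equation}\label{B1}
\begin{gathered}
\|P_K\|_{L^2}\lesssim1+\|V\|_{H^K},\qquad \|P_K\|_{L^4(\Gamma_t)}\lesssim Y_{K+1},\\
|\Theta_J|_0\lesssim Y_{J+1},\qquad \|\Theta_J\|_{L^4(\Gamma_t)}\lesssim Y_{J+3/2} .
\end{gathered}
\end{equation}
If $(r,d)$ is admissible and $1\le J\le r-2$, then:
\begin{gather}
\|P_r\|_{H^{-d}}+|\Rr_r|_{-d}\lesssim Y_{r-d},\label{B2}\\
\|P_{r-1}\|_{H^{s-2}}+|\Rr_{r-1}|_{1/2}+|\Theta_J\Theta_{r-1-J}|_0\lesssim\Lo_r .\label{B3}
\end{gather}
Moreover, $Y_r\sim\E_r$ for integers $r\ge3$.
\end{lemma}
\begin{proof}
We first remove time derivatives from $P_K$ using \eqref{mom} and \eqref{mass}. In a chart, $\Theta_J$ is a sum of products of $\pa^{j_i+1}\psi$ with $\sum j_i\le J$, with coefficients smooth in $\pa\psi$. Since $\pa V$ and $\pa\psi$ are bounded, \eqref{B1} follows from the Gagliardo--Nirenberg, trace and Sobolev inequalities.

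For \eqref{B2} with $d=0$, consider $P_K\Theta_{r-K}$. If $K=1$, we use the bound for $|\Theta_{r-1}|_0$. If $2\le K\le r-1$, we place both factors in $L^4$. By \eqref{convex}, this gives $Y_{K+1}Y_{r-K+3/2}\lesssim Y_{5/2}Y_r\lesssim Y_r$.

For $d>0$, the terms $P_1\pa^3V$ and $P_1\Theta_0\pa^3\psi$ are handled by (S1) and (S2), and $P_1\Theta_1\Theta_1$ is bounded in $L^2(\Gamma_t)$. The remaining terms are $P_2P_2$ and $P_2\Theta_1$. By H\"older's and Sobolev's inequalities:
\[
L^3\cdot H^{1-d}\subset H^{-d}\ \text{ on }\D_t,\qquad H^{1/2-d}\cdot L^4\subset H^{-d}\ \text{ on }\Gamma_t .
\]
This proves \eqref{B2}.

For $r=3$, \eqref{B3} follows from \eqref{apriori} and (S2), since $\Rr_2=P_1\Theta_1$. For $r\ge4$, interpolation between $L^2$ and $H^1$ bounds the first two terms by $Y_{r-1}^{3-s}Y_r^{s-2}$ and $(Y_{r-1}Y_r)^{1/2}$. The third is bounded by $Y_{J+3/2}Y_{r-J+1/2}\lesssim Y_{r-1/2}$. Since $Y_s\lesssim1$, each of these is $O(Y_r^\vartheta)$ for some $\vartheta<1$.

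Finally, in a chart $Z^{r-2}\theta$ is a uniformly injective linear function of $\pa^r\psi$, plus terms $\Theta_J\Theta_{r-1-J}$. So $\E_r\lesssim Y_r\lesssim\E_r+\Lo_r$, and the last term can be absorbed.
\end{proof}

\end{document}
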